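\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\cA{\mathcal A}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cP{\mathcal P}
\newcommand\cZ{\mathcal Z}
\newcommand\bC{\mathbb C}
\newcommand\bZ{\mathbb Z}
\newcommand\hZ{\widehat Z}
\newcommand\ol{\overline}
\newcommand\sm{\smallsetminus}
\DeclareMathOperator\Map{Map}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\tp{tp}
\DeclareMathOperator\id{id}

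\title{Topological orders in odd dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the partition functions of all topological quantum field theories of odd dimension $2m+1\geq5$ that have a single state on the sphere. Each is obtained, in a unique way, by gauging a finite higher group in an abelian Chern--Simons theory of $m$-form fields, by which we mean a theory whose value on a boundary is a Gauss sum over the middle cohomology of the bulk. We assume only Atiyah's axioms: the theory need not be extended, semisimple or unitary, and it may depend on a spin structure or a background gauge field. It follows that these partition functions have no moduli, take cyclotomic values, and are reflection positive exactly when they are positive on the sphere. The proof combines surgery theory with a criterion, valid in any $(\infty,1)$-category with finite colimits, for a function to be a finite path integral.
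\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

In high dimensions, the known topological orders are assembled from two ingredients: finite gauge fields and, when the spacetime dimension is odd, abelian Chern--Simons fields of middle degree. This paper proves that in odd dimensions $n\geq5$ there are no others. Section~\ref{intro.global} explains the question and our hypotheses, \S\ref{intro.gauss} describes the two ingredients, and \S\ref{intro.results} states the classification and compares it with earlier work. Section~\ref{sec.criterion} is pure category theory and can be read on its own. Sections~\ref{sec.ungauge} and~\ref{sec.middle} use it to extract first the gauge fields and then the Chern--Simons fields, and Section~\ref{sec.converse} proves the converse.

\begin{remark}
What we classify are partition functions. A unitary TQFT is determined by its partition function \cite{MW}, so in the unitary case nothing is lost. We do not treat theories with nilpotent local operators, and we do not construct extensions down to points. The only higher category theory in the proofs is that of colimits and ind-objects in $(\infty,1)$-categories.
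\end{remark}

\subsection{Global vs local TQFTs}\label{intro.global}

Gaiotto and Johnson-Freyd \cite{GJF} ask why gapped phases of matter should correspond to TQFTs. They point out that the question is hardest for Atiyah's global notion of TQFT \cite{At}, which records numbers and vector spaces but nothing local. Their response is to work with fully extended theories, built from the vacuum by iterated condensation. This leaves open how much has been excluded. Some Chern--Simons theories are not condensates of the vacuum, and a priori there could also be many global TQFTs that come from no local fields at all. We will settle this, in odd dimensions, by listing the global theories.

Throughout the paper,
$$ n=2m+1\geq5, \qquad k=m+1. $$
Fix a connected CW complex $B$ with finite skeleta, equipped with a stable vector bundle. We assume that $\pi_1B$ is finite and that the universal cover of $B$ has no rational homology in degree $n$. Examples are a point, $B\mathrm O$, $B\mathrm{SO}$, $B\mathrm{Spin}$, $B\mathrm{Pin}^\pm$, and their products with the classifying space of a compact Lie group. If $K$ is a space over $B$, a \emph{$K$-manifold} is a compact smooth manifold with a map to $K$ and a stable isomorphism between its tangent bundle and the pulled-back bundle. We write $\ol M$ for $M$ with the opposite structure. Spheres and their products carry their standard bounding structures.

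\begin{definition}
A \emph{partition function} is a complex-valued isomorphism invariant $Z$ of closed $n$-dimensional $B$-manifolds with $Z(\emptyset)=1$ and $Z(M\sqcup M')=Z(M)Z(M')$. For a closed $(n-1)$-dimensional $B$-manifold $Y$, let $\rk_Z(Y)$ be the rank of the matrix $Z(W\cup_Y\ol{W'})$, where $W$ and $W'$ range over the $B$-manifolds with boundary $Y$.
\begin{itemize}
\item $Z$ is \emph{simple} if $Z(S^n)\neq0$ and every surgery on a $0$-sphere divides $Z$ by $Z(S^n)$.
\item $Z$ is \emph{tame} if, for all $(n-1)$-dimensional $B$-cobordisms $P_-:\emptyset\to S$, $P:S\to S$ and $P_+:S\to\emptyset$, the ranks of the \emph{chains} $Y_r=P_+\circ P^r\circ P_-$ are finite and grow at most exponentially in $r$.
\item $Z$ is \emph{reflection positive} if all the matrices $Z(W\cup_Y\ol{W'})$ are positive semidefinite.
\end{itemize}
\end{definition}

Tameness bounds the ground state degeneracy of a periodic sample by an exponential in its length, as one expects of any lattice system with finite-dimensional sites.

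\begin{example}\label{eg.tqft}
Let $\cZ$ be a TQFT, that is, a symmetric monoidal functor from $n$-dimensional $B$-cobordisms to complex vector spaces. Its partition function is tame. Indeed $\rk_Z(Y_r)\leq\dim\cZ(Y_r)=Z(S^1\times Y_r)$, where the circle has the framing that computes traces, and the right side is a matrix element of the $r$th power of $\cZ(S^1\times P)$. The same argument, with the other framing, applies to theories valued in super vector spaces that obey the spin-statistics relation.

If $\cZ(S^{n-1})$ is one-dimensional, then $Z$ is also simple. The two disks are the unit and counit of an algebra and a coalgebra structure on this line, so both are nonzero, and their composite is $Z(S^n)\neq0$ in either order.

An oriented TQFT for which the algebra $\cZ(S^{n-1})$ is semisimple is a direct sum of theories with one state on the sphere \cite{Sa}. This covers all unitary and all once-extended oriented theories \cite{Re,No}.
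\end{example}

\subsection{Gauging and Gauss sums}\label{intro.gauss}

A space $E$ is \emph{$\pi$-finite} if it has finitely many components, each with finitely many nonzero homotopy groups, all finite. A function $\varphi$ on $\pi_0E$ then has an integral
$$ \int_E\varphi=\sum_{x\in\pi_0E}\varphi(x)\prod_{j\geq1}|\pi_j(E,x)|^{(-1)^j}, $$
and we put $|E|=\int_E1$. Fubini's theorem holds for maps of $\pi$-finite spaces \cite[\S2.1]{RSP}. If $X\to B$ has $\pi$-finite fibres and $Z'$ is a partition function for $X$-manifolds, its \emph{gauging} is
$$ Z(M)=\int_{f\in\Map_B(M,X)}Z'(M,f). $$

To describe the second ingredient, suppose that $X$ is connected. Let $A$ be a module over $\pi_1X$, regarded as a local system. Consider pairs $(V,b)$, where $V$ is a $2k$-dimensional $X$-manifold, possibly with boundary, and $b\in H^k(V,\partial V;A)$. A bordism from $(V,b)$ to $(V',b')$ is an $X$-manifold $U$ with $\partial U=V\cup C\cup\ol{V'}$, where $C$ is a cobordism between the two boundaries, together with a class in $H^k(U,C;A)$ restricting to $b$ and $b'$. Write $\Omega(A)$ for the group of bordism classes. It is the bordism group of the $K(A,k)$-bundle over $X$ relative to its zero section. If $V$ is a codimension-zero submanifold of the interior of $V'$, then $b$ can be \emph{extended by zero} to $V'$, and this does not change its class in $\Omega(A)$.

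When $A$ is finite and $\omega:\Omega(A)\to\bC^\times$ is a character, we define the \emph{Gauss sum}
$$ G(V)=\prod_{j\geq1}|H^{k-j}(V,\partial V;A)|^{(-1)^j}\sum_{b\in H^k(V,\partial V;A)}\omega(V,b). $$
This is the integral of $\omega$ over the space of sections of the $K(A,k)$-bundle on $V$ that vanish on $\partial V$.

\begin{definition}
A \emph{Chern--Simons datum} on $X$ consists of a finite $\pi_1X$-module $A$, a character $\omega$ of $\Omega(A)$, and a square root $\lambda$ of $|A|^{(-1)^m}$, such that $\lambda^{\chi(V)}G(V)=1$ for every closed $V$. A \emph{Chern--Simons partition function} with this datum is a partition function $Z'$ for $X$-manifolds such that, for every $2k$-dimensional $X$-manifold $V$,
\begin{equation}\label{eq.CS}
Z'(\partial V)=\lambda^{\chi(V)}G(V).
\end{equation}
\end{definition}

The condition on closed manifolds is anomaly cancellation. Proposition~\ref{prop.exist} shows that every datum has a partition function, unique up to a character of the bordism group $\Omega_n(X)$.

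\begin{example}\label{eg.toric}
Take $X=B\mathrm O$ and $A=(\bZ/2)^2$, and write $b=(b_1,b_2)$. With $\omega=(-1)^{\int b_1b_2}$ and $\lambda=2^{(-1)^m}$, Poincar\'e duality and the exact sequence of the pair turn the right side of \eqref{eq.CS} into $|\Map(\partial V,K(\bZ/2,m))|$. This is the toric code of $m$-form fields. With $\omega=(-1)^{\int b_1^2+b_1b_2+b_2^2}$, the Gauss sum of a closed manifold acquires the sign $(-1)^{\int v_k^2}=(-1)^{\chi(V)}$, where $v_k$ is the Wu class. So $\lambda=-2^{(-1)^m}$ gives a second datum, a relative of the three-fermion theory.
\end{example}

\subsection{The classification}\label{intro.results}

Call a map $X\to B$ \emph{admissible} if its fibres are connected and $\pi$-finite, with $\pi_j=0$ for all $j\geq m$. Our main result is:

\begin{theorem}\label{thm.main}
A partition function $Z$ in dimension $n=2m+1\geq5$ is simple and tame if and only if it is the gauging of a Chern--Simons partition function $Z'$ along an admissible map $X\to B$. The tuple $(X,A,\omega,\lambda,Z')$ is determined by $Z$ up to equivalence over $B$.
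\end{theorem}

By Example~\ref{eg.tqft}, this applies to every TQFT with one state on the sphere. Here are some consequences whose statements do not mention gauge fields.

\begin{corollary}\label{cor.main}
For given $B$ and odd $n\geq5$, there are only countably many simple tame partition functions. Each satisfies $Z(\ol M)=\ol{Z(M)}$, all its values are cyclotomic numbers, and $Z(S^n)^2$ is a positive rational number. It is reflection positive if and only if $Z(S^n)>0$.
\end{corollary}

\begin{example}
Let $n=5$ and $B=B\mathrm{SO}$. The fibre of an admissible map is $B\Gamma$ for a finite group $\Gamma$. Since $B$ is simply connected, the map is classified by a degree-two class with values in the centre of $\Gamma$, that is, by a central element $\zeta$ with $\zeta^2=1$. Thus $X$ is the classifying space of $(\mathrm{Spin}\times\Gamma)/\langle(-1,\zeta)\rangle$. Every bosonic $(4+1)$-dimensional topological order is therefore a $\Gamma$-gauge theory, with emergent fermions if $\zeta\neq1$, coupled to a Chern--Simons theory of $2$-form fields.
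\end{example}

The proof has three steps. Theorem~\ref{thm.criterion} recognizes the functions on a category that count maps into a fixed object. Surgery below the middle dimension turns $Z$ into a function on finite complexes, and the object it counts maps into is $X$ (Theorem~\ref{thm.ungauge}). Surgery in the middle dimension then turns the ungauged theory into a function on $\pi_1X$-modules, and the object it counts maps into is $A$ (Theorem~\ref{thm.middle}).

\begin{remark}
Earlier classifications of topological orders begin from local data. Once-extended theories in dimension three are treated in \cite{BDSV,Lim}. In dimension four, the strategy of ungauging the low-dimensional operators is due to Lan, Kong and Wen \cite{LKW,LW} and was developed by Johnson-Freyd \cite{JF}. Closest to our theorem is the work of Johnson-Freyd and Yu \cite{JFY}, who start from a higher fusion category of operators in dimension five and reduce it to a finite abelian group with a pairing. Johnson-Freyd and Reutter have announced an analysis of fully extended framed theories in all dimensions \cite{JFR}. The shape of our answer, and the relevance of surgery, are anticipated by these works. What is new here is a proof in all odd dimensions $n\geq5$, and the fact that no category of operators has to be assumed.
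\end{remark}

\begin{remark}
Surgery has been used to bound what TQFTs can detect, under assumptions of unitarity or semisimplicity, in \cite{FKN,KT,Re,RSP,No}. Our use of it in \S\ref{subsec.ungauge} is modelled on Kreck's stable classification \cite{Kr}, and Reutter and Schommer-Pries \cite{RSP} proved the uniqueness of $X$ for gaugings of invertible theories. Finite path integrals are developed in \cite{Qu,FHLT,RSP}. Characters of groups like $\Omega(A)$ and their Gauss sums go back to Brown \cite{Br}, and the description of abelian Chern--Simons theory as the boundary of a finite gauge theory appears in \cite{FHLT}.
\end{remark}

\begin{remark}
Theorem~\ref{thm.criterion} is a homotopical relative of the characterizations of homomorphism counts by Freedman, Lov\'asz and Schrijver \cite{FLS,LS}, from which we take the gluing algebras. We replace their positivity hypothesis by a bound on growth. The representing object is built as a Fra\"iss\'e limit; compare \cite{HS}.
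\end{remark}

\section{Recognizing finite path integrals}\label{sec.criterion}

This section characterizes the functions of the form $K\mapsto\int_{\Map(K,X)}\omega$. All colimits are homotopy colimits.

\subsection{The criterion}

Let $\cK$ be a small $(\infty,1)$-category with finite colimits, and let $h$ be a functor from $\cK$ to commutative monoids, written additively. We extend $h$ to $\Ind(\cK)$ by filtered colimits, and we leave pushforwards out of the notation when the map is clear. Suppose given numbers $z(K,\alpha)\in\bC$, for $K\in\cK$ and $\alpha\in h(K)$, invariant under equivalences.

For $L\in\cK$, consider the vector space freely spanned by the equivalence classes of pairs $(L\to K,\alpha)$. It is a commutative algebra under
$$ (L\to K,\alpha)\cdot(L\to K',\alpha')=(L\to K\sqcup_LK',\alpha+\alpha'), $$
and $z$ is a linear functional on it. Let $\cA(L)$ be its quotient by the ideal of those $a$ with $z(aa')=0$ for all $a'$.

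Given $g:L\to L'$, write $L_r=L'\sqcup_L\dots\sqcup_LL'$ with $r$ copies of $L'$, so that $L_0=L$. The \emph{codiagonal} of $g$ is the fold map $\nabla g:L_2\to L'$. Call $g$ \emph{invisible} if $z(K\sqcup_LL',\alpha)=z(K,\alpha)$ for all $L\to K$ and $\alpha\in h(K)$. Invisible maps are stable under cobase change. The \emph{depth} of $g$ is the least $d$ such that $\nabla^dg,\nabla^{d+1}g,\dots$ are all invisible.

\begin{theorem}\label{thm.criterion}
Suppose that:
\begin{enumerate}
\item[(Z1)] $z(\emptyset,0)=1$ and $z(K\sqcup K',\alpha+\alpha')=z(K,\alpha)z(K',\alpha')$.
\item[(Z2)] For every $g$, the dimensions of the $\cA(L_r)$ are finite and grow at most exponentially in $r$.
\item[(Z3)] Every $g$ has finite depth.
\end{enumerate}
Then there are an object $X\in\Ind(\cK)$, with $\Map(K,X)$ $\pi$-finite for all $K\in\cK$, and a monoid homomorphism $\omega:h(X)\to(\bC,\times)$, such that
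\begin{equation}\label{eq.represent}
z(K,\alpha)=\int_{f\in\Map(K,X)}\omega(f_*\alpha).
\end{equation}
The pair $(X,\omega)$ is unique up to equivalence. Maps of depth zero induce equivalences on $\Map(-,X)$. For each $f:K\to X$ there is an algebra homomorphism $\cA(K)\to\bC$ sending $(\id_K,\alpha)$ to $\omega(f_*\alpha)$.
\end{theorem}

The idea is that the characters of $\cA(L)$ are shadows of the maps $L\to X$. We first show that they carry positive weights. We then build an object in which all of them are realized, and count.

\subsection{Types}

A map $g:L\to L'$ gives an algebra homomorphism $g^\sharp$ by pushing out, and a linear map $\int_g$ by precomposing:
$$ g^\sharp(L\to K,\alpha)=(L'\to K\sqcup_LL',\alpha),\qquad \textstyle\int_g(L'\to K,\alpha)=(L\to K,\alpha). $$
They satisfy $\int_g(g^\sharp a\cdot b)=a\int_gb$ and $z(\int_gb)=z(b)$, so they descend to maps between $\cA(L)$ and $\cA(L')$. If $g'$ is the cobase change of $g$ along $u$, and $u'$ is that of $u$ along $g$, then
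\begin{equation}\label{eq.basechange}
\textstyle u^\sharp\int_g=\int_{g'}u'^\sharp.
\end{equation}

A \emph{type} of $L$ is an algebra homomorphism $t:\cA(L)\to\bC$. We write $a(t)$ for its value on $a$, and $1_t$ for the corresponding primitive idempotent. Each $L$ has finitely many types, and types of $L'$ restrict along $g^\sharp$ to types of $L$. By (Z1), $\cA(\emptyset)=\bC$.

Fix $g$, and let $g_r:L_r\to L_{r+1}$ be the inclusion of the first $r$ copies. For $b\in\cA(L')$, let $b_i\in\cA(L_r)$ be its image under the inclusion of the $i$th copy. Put
$$ \textstyle\delta=\int_{\nabla g}1\in\cA(L_2),\qquad c=(\nabla g)^\sharp\delta\in\cA(L'), $$
and let $\delta_{ij}=\delta_{ji}\in\cA(L_r)$ be the image of $\delta$ under the inclusion of copies $i\neq j$. Multiplication by $\delta_{ij}$ glues these two copies together. Hence
\begin{equation}\label{eq.delta}
\textstyle\delta_{ij}b_i=\delta_{ij}b_j,\qquad \delta_{ij}\delta_{il}=\delta_{ij}\delta_{jl},\qquad \delta_{ij}^2=c_i\delta_{ij},\qquad \int_{g_r}\delta_{i,r+1}b_{r+1}=b_i.
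\end{equation}
If $c$ is invertible, the elements $p_{ij}=c_i^{-1}\delta_{ij}$ are therefore idempotents, with $p_{ij}=p_{ji}$ and $p_{ij}p_{il}=p_{ij}p_{jl}$. In that case we call a type of $L_r$ \emph{separated} if every $p_{ij}$ vanishes on it.

\begin{lemma}\label{lem.bell}
If $c$ is invertible, then $L_r$ has no separated type for large $r$.
\end{lemma}

\begin{proof}
Otherwise every $L_s$ has one. A partition of $\{1,\dots,r\}$ into $s$ blocks gives a fold map $L_r\to L_s$. Restrict a separated type along it. On the resulting type, $p_{ij}$ is $1$ if $i$ and $j$ lie in the same block and $0$ otherwise. So $L_r$ has at least as many types as there are partitions of an $r$-element set. This grows faster than any exponential, contradicting (Z2).
\end{proof}

\begin{proposition}\label{prop.weights}
For every $g:L\to L'$, the element $c$ is invertible, and there are positive rational numbers $w_g(t')$, indexed by the types of $L'$, such that
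$$ \Bigl(\int_gb\Bigr)(t)=\sum_{t'|_L=t}w_g(t')\,b(t') $$
for all $b\in\cA(L')$ and all types $t$ of $L$.
\end{proposition}

\begin{proof}
The formula for $\nabla g$ shows that $c(t')=\delta(t'|_{L_2})$ is a positive rational number for every $t'$, so that $c$ is invertible. We prove the formula by induction on depth.

In depth zero, $g^\sharp$ and $\int_g$ are mutually inverse, and the weights are $1$. Indeed $\int_g1=1$ because $g$ is invisible. In the other order, $g^\sharp\int_g$ replaces $K$ by $K\sqcup_LL'$, and the map $K\sqcup_LL'\to K$ is a cobase change of the invisible map $\nabla g$.

Now suppose the formula known for $\nabla g$. Fix a type $t'$ of $L'$, with restriction $t$, and consider the idempotents
$$ \eta_r=\prod_i(1_{t'})_i\prod_{i<j}(1-p_{ij})\in\cA(L_r). $$
We have $\eta_1\neq0$. By Lemma~\ref{lem.bell} there is a largest $r$ with $\eta_r\neq0$. Let $b\in1_{t'}\cA(L')$. Since $\eta_{r+1}=0$ and the idempotents $\eta_rp_{i,r+1}$ are orthogonal,
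$$ \eta_rb_{r+1}=\sum_{i=1}^r\eta_r\,p_{i,r+1}\,b_{r+1}. $$
Apply $\int_{g_r}$ and evaluate on a type where $\eta_r$ equals $1$. By \eqref{eq.basechange} and \eqref{eq.delta}, the result is $(\int_gb)(t)=r\,b(t')/c(t')$. On the other types of $L$, the element $\int_gb$ vanishes, because $b=g^\sharp(1_t)b$. So we may take $w_g(t')=r/c(t')$.
\end{proof}

\begin{corollary}\label{cor.amalgam}
Types of $L'$ and $L''$ with the same restriction to $L$ extend to a common type of $L'\sqcup_LL''$.
\end{corollary}

\begin{proof}
Call them $t'$ and $t''$. Apply \eqref{eq.basechange} to $1_{t'}$ and evaluate on $t''$. The left side is $w_g(t')\neq0$. The right side is a sum over the common extensions.
\end{proof}

\subsection{Constructing the target}

A type of an ind-object is a compatible family of types of the objects of $\cK$ mapping to it. Corollary~\ref{cor.amalgam} remains true when $L''$ is an ind-object, because a cofiltered limit of nonempty finite sets is nonempty. If $X$ is equipped with a type, then each $f:L\to X$ has a type $\tp f$. Say that $X$ is \emph{saturated} if, for all $g:L\to L'$ and $f:L\to X$, every type of $L'$ restricting to $\tp f$ is the type of an extension of $f$.

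\begin{proof}[Proof of Theorem~\ref{thm.criterion}]
The small object argument gives a saturated $X$. Start from $\emptyset$ with its unique type. Well-order the extension problems for the object built so far, and solve each by pushing out along $g$ and extending the type by Corollary~\ref{cor.amalgam}. Repeat countably many times.

Let $E=E(g,f)$ be the fibre of $\Map(L',X)\to\Map(L,X)$ over $f$. We claim that $E$ is $\pi$-finite and that
\begin{equation}\label{eq.integrate}
\Bigl(\int_gb\Bigr)(\tp f)=\int_{x\in E}b(\tp x).
\end{equation}
We again use induction on depth. The space of paths in $E$ from $x$ to $y$ is $E(\nabla g,(x,y))$. If $g$ has depth zero, then exactly one type lies over $\tp f$, so $E$ is nonempty. The same applies to all iterated path spaces of $E$. Hence $E$ is contractible and \eqref{eq.integrate} holds.

Suppose the claim known for $\nabla g$. Then the path spaces of $E$ are $\pi$-finite, and $\delta(\tp(x,y))$ is the cardinality of the space of paths from $x$ to $y$. Thus $c(\tp x)=|\Omega_xE|$, and $p_{12}(\tp(x,y))$ is $1$ or $0$ according to whether or not $x$ and $y$ lie in the same component. By Lemma~\ref{lem.bell}, $E$ has finitely many components. Choose representatives $x_1,\dots,x_r$, giving a map $\mathbf x:L_r\to X$. By saturation, $\sum_ip_{i,r+1}$ equals $1$ on every type of $L_{r+1}$ over $\tp\mathbf x$. Proposition~\ref{prop.weights}, with \eqref{eq.basechange} and \eqref{eq.delta}, now gives
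$$ \Bigl(\int_gb\Bigr)(\tp f)=\Bigl(\int_{g_r}\sum_ip_{i,r+1}b_{r+1}\Bigr)(\tp\mathbf x)=\sum_i\frac{b(\tp x_i)}{|\Omega_{x_i}E|}, $$
which is \eqref{eq.integrate}.

The map $\alpha\mapsto(\id_K,\alpha)$ is a monoid homomorphism $h(K)\to\cA(K)$, natural in $K$. So $\omega(f_*\alpha)=(\id_K,\alpha)(\tp f)$ defines a homomorphism on $h(X)$. Equation \eqref{eq.represent} is \eqref{eq.integrate} for $\emptyset\to K$.

It remains to prove uniqueness. Let $(X',\omega')$ be another pair with $\pi$-finite mapping spaces that satisfies \eqref{eq.represent}, and write $E'$ for its extension spaces. Send $(g:L\to K,\alpha)$ to the function
$$ f\longmapsto\int_{x\in E'(g,f)}\omega'(x_*\alpha) $$
on $\pi_0\Map(L,X')$. This is an algebra homomorphism, and by Fubini it carries $z$ to integration. Its image is the algebra of functions on a quotient set, where integration with positive weights gives a nondegenerate pairing. So the image is $\cA(L)$. In this way $X'$ acquires a type, and \eqref{eq.integrate} holds for $X'$ by Fubini. Taking $b=1_{t'}$ and using Proposition~\ref{prop.weights}, we see that $X'$ is saturated.

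Following the construction of $X$ one pushout at a time, we obtain a type-preserving map $X\to X'$. It pulls $\omega'$ back to $\omega$. The induced maps $E\to E'$ are equivalences, by induction on depth. In depth zero both spaces are contractible. In general the statement for $\nabla g$ says that $E\to E'$ is an inclusion of components, and $|E|=|E'|$ by \eqref{eq.integrate}. Taking $L=\emptyset$ shows that $X\to X'$ is an equivalence.
\end{proof}

\section{Ungauging}\label{sec.ungauge}

The goal of this section is to remove from a simple tame partition function all dependence on surgeries outside the middle dimension. A map is \emph{$j$-connected} if, up to equivalence, it is given by attaching cells of dimension greater than $j$.

\subsection{Subcritical handles}

A cobordism $U$ of $K$-manifolds from $M$ to $M'$, where $\dim M=n$, is \emph{subcritical} if it is built on $M$ from handles of index at most $m$. We will use three standard facts.

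\begin{lemma}\label{lem.handles}
Let $K$ be a finite complex over $B$.
\begin{enumerate}
\item A $K$-manifold of dimension at least $2j$ can be made $j$-connected over $K$ by finitely many surgeries in its interior, whose traces are handles of index at most $j$.
\item Let $\dim M=n$ and $j\leq m$. Every homotopy class of maps $(D^j,S^{j-1})\to(K,M)$ is the core of a $j$-handle on $M$, and the class determines the resulting cobordism of $K$-manifolds.
\item Two subcritical cobordisms starting at $M$ can be continued to a common manifold, each by attaching the handles of the other.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \cite[Theorem 1.2]{W1}. For (2), general position turns maps and homotopies of $S^{j-1}$ into embeddings and isotopies. The normal bundle is then a rank $n+1-j$ reduction, over $S^{j-1}$, of a stable bundle on $D^j$. A handle with its structure is an extension of this reduction over $D^j$. The extension exists and is unique because $\mathrm O/\mathrm O(n+1-j)$ is $j$-connected. For (3), attaching spheres have dimension less than $m$, so they can be made disjoint.
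\end{proof}

In particular, a handle whose class is zero is \emph{trivial}: it can be cancelled by a $(j+1)$-handle, and for $j\geq1$ its effect is connected sum with $S^j\times S^{n-j}$. If $Z$ is simple, attaching it multiplies $Z$ by
$$ \rho_j=Z(S^j\times S^{n-j})/Z(S^n). $$

\begin{definition}
A partition function $Z'$ is \emph{reduced} if there is $\lambda\in\bC^\times$ such that $Z'(M')=\lambda^{\chi(U,M)}Z'(M)$ for every subcritical cobordism $U$ from $M$ to $M'$. Necessarily $\lambda=Z'(S^n)$.
\end{definition}

\begin{theorem}\label{thm.ungauge}
A simple tame partition function $Z$ is the gauging of a reduced partition function $Z'$ along an admissible map $X\to B$, and the pair $(X,Z')$ is unique up to equivalence. Moreover, the ranks $\rk_{Z'}(\bigsqcup_rS^m\times S^m)$ are finite and grow at most exponentially in $r$.
\end{theorem}

We fix such a $Z$ for the rest of the section. The first task is to show that $\rho_m\neq0$. This is the point at which one might expect to need unitarity or semisimplicity.

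\subsection{Trivial handles are invertible}

Recall that a morphism $f$ in a rigid symmetric monoidal category is \emph{negligible} if $\operatorname{tr}(ff')=0$ for all $f'$. The next lemma is a known consequence of Deligne's theorem; the statement about traces in its proof is a special case of a result of Etingof and Penneys \cite{EP}.

\begin{lemma}\label{lem.deligne}
Let $\cP$ be a $\bC$-linear symmetric monoidal category whose objects are the tensor powers of a self-dual object. Suppose that $\End(1)=\bC$, that no nonzero morphism is negligible, and that the dimensions of the endomorphism algebras of these powers are finite and grow at most exponentially. Then $\cP$ has a linear symmetric monoidal functor to super vector spaces.
\end{lemma}

\begin{proof}
For large $N$, the group algebra of $S_N$ cannot act faithfully on the $N$th power of a given object. So every object is killed by some Schur functor. This remains true after adjoining direct sums and summands, which we now do.

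Suppose that a nilpotent endomorphism has nonzero trace, and let $f$ be its highest power with nonzero trace. Then the trace of any Schur functor of degree $N$ applied to $f$ is a nonzero multiple of $(\operatorname{tr}f)^N$, a contradiction. So the radical of every endomorphism algebra is negligible, hence zero, and the category is semisimple abelian. Deligne's theorem \cite{De} says that a finitely generated tensor category over $\bC$ in which every object is killed by a Schur functor has a fibre functor to super vector spaces.
\end{proof}

\begin{proposition}\label{prop.rho}
We have $\rho_j\neq0$ for $1\leq j\leq m$.
\end{proposition}

\begin{proof}
Simplicity gives $\rho_1=Z(S^n)^{-1}$. Let $2\leq j\leq m$ and suppose that $\rho_{j-1}\neq0$. We will exhibit $\rho_{j-1}\rho_j$ as the dimension of a Hopf algebra, using the category of group presentations studied in \cite{Qu,Bo}.

To a finite group presentation $\Pi$, associate a stably framed $(n+1)$-manifold $N_\Pi$. It has one $0$-handle, a trivial $(j-1)$-handle for each generator, and a $j$-handle for each relator, attached along the corresponding element of $\pi_{j-1}$. (This group is free if $j=2$ and free abelian otherwise.) Lemma~\ref{lem.handles}(2), with $K$ a point, shows that $N_\Pi$ is well defined and is unchanged by the following moves:
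\begin{enumerate}
\item[(a)] Invert or conjugate a relator, or multiply it by another relator.
\item[(b)] Add or remove a generator $x$ together with a relator $xw^{-1}$, where $x$ occurs nowhere else.
\end{enumerate}
For (a), attach the handle in question last; its class changes at most by a reflection of the core. For (b), the two handles can be chosen to cancel. Put $\Phi(\Pi)=Z(\partial N_\Pi)/Z(S^n)$. Since $Z$ is simple, $\Phi$ is multiplicative under disjoint union of presentations.

Define a category whose objects are the natural numbers. A morphism $r\to s$ is a presentation with $r$ incoming and $s$ outgoing words in its generators. We identify morphisms related by (a), (b), or the multiplication of one of these words by a consequence of the relators. To compose, take the disjoint union and add $s$ relators equating the matching words. The category is symmetric monoidal, and the object $1$ is self-dual. Linearize it, evaluate closed presentations by $\Phi$, and divide by negligible morphisms. Call the result $\cP$.

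We bound $\dim\Hom_\cP(0,r)$. Given morphisms $0\to r$ and $r\to0$, the moves let us assume that in both the $r$ words are distinct generators $x_1,\dots,x_r$. Their composite is then the union of the two presentations along these generators. The manifold associated to $\langle x_1,\dots,x_r\mid\ \rangle$ is $N\times[0,1]$, where $N=\natural_r\,S^{j-1}\times D^{n-j+1}$. Attach the remaining handles of one presentation to $N\times\{0\}$, and those of the other to $N\times\{1\}$. The boundary is then divided by $\partial N$ into two parts, each depending on only one of the morphisms. So $\dim\Hom_\cP(0,r)\leq\rk_Z(\#_r\,S^{j-1}\times S^{n-j})$. These connected sums are chains, so Lemma~\ref{lem.deligne} applies.

Homomorphisms of free groups give morphisms of $\cP$, and they make the object $1$ a commutative Hopf algebra, with coproduct $x\mapsto yz$. Its image is a finite-dimensional supercommutative Hopf superalgebra $\cH$. The superdimension of $\cH$ is the trace of the identity, which is $\Phi\langle x\mid1\rangle=\rho_{j-1}\rho_j$. The presentation $\langle x\mid\ \rangle$ with incoming word $x$ gives a functional $I\in\cH^*$ with $I(1)=\rho_{j-1}$. The change of generators $(y,z)\mapsto(y,yz)$ is a composite of moves, and it shows that $(\id\otimes I)\Delta=1\cdot I$. In other words, $\xi I=\xi(1)I$ for all $\xi\in\cH^*$.

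By Kostant's theorem \cite{Ko}, a finite-dimensional supercocommutative Hopf superalgebra over $\bC$, such as $\cH^*$, is the semidirect product of a group algebra with the exterior algebra on its odd primitive elements. Suppose that $\xi\neq0$ is odd and primitive. Then $\xi I=0$. Since $\cH^*$ is free over $\bC[\xi]/\xi^2$, we get $I\in\xi\cH^*$ and hence $I(1)=0$, contrary to assumption. So $\cH^*$ is a group algebra, and $\rho_{j-1}\rho_j$ is the order of the group.
\end{proof}

\subsection{From manifolds to complexes}\label{subsec.ungauge}

Put $\lambda=\rho_m^{(-1)^m}$, and let $K$ be a finite complex over $B$.

\begin{lemma}\label{lem.stable}
Let $U$ be a subcritical cobordism from $M$ to $M'$, both of which are closed and $m$-connected over $K$. Then $Z(M')=\lambda^{\chi(U,M)}Z(M)$.
\end{lemma}

\begin{proof}
On a manifold that is $m$-connected over $K$, every handle of index at most $m$ is trivial, and attaching an $m$-handle preserves $m$-connectivity. This proves the lemma when $U$ has only $m$-handles. In general we use induction on the numbers of handles of index $0,1,\dots,m-1$, ordered lexicographically.

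Let $j<m$ be the least index that occurs, and attach a $j$-handle first. It is trivial, so some $(j+1)$-handle cancels it. By Lemma~\ref{lem.handles}(3), we may attach this extra handle to $M'$ instead. The result $M''$ is obtained from $M$ by the other handles of $U$. The extra handle is trivial on $M'$. If $j+1=m$, then $M''$ is $m$-connected over $K$ and $Z(M'')=\rho_mZ(M')$, and we apply the inductive hypothesis to $M''$. If $j+1<m$, we return from $M''$ to $M'$ by a $(j+2)$-handle. This trades a $j$-handle of $U$ for a $(j+2)$-handle, and the inductive hypothesis applies again.
\end{proof}

For any closed $n$-dimensional $K$-manifold $M$, choose a subcritical cobordism $U$ from $M$ to some $M'$ that is $m$-connected over $K$, and set
$$ z(K,M)=\lambda^{-\chi(U,M)}Z(M'). $$
Any two choices can be continued to a common $m$-connected manifold by Lemma~\ref{lem.handles}, so $z$ is well defined by Lemma~\ref{lem.stable}. For every subcritical cobordism $U$ from $M$ to $M'$ we then have
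\begin{equation}\label{eq.zreduced}
z(K,M')=\lambda^{\chi(U,M)}z(K,M).
\end{equation}

\begin{lemma}\label{lem.rank}
Let $Y$ be a closed $(n-1)$-dimensional $L$-manifold, where $L$ is a finite complex over $B$. Let $Y^+$ be obtained from $Y$ by handles of index less than $m$, and suppose that $Y^+\to L$ is $(m-1)$-connected. Consider the matrix
$$ z(K\sqcup_LK',\,W\cup_Y\ol{W'}), $$
whose rows and columns are indexed by maps $L\to K$ of finite complexes over $B$ together with $K$-manifolds $W$ bounded by $Y$. Its rank is at most $\rk_Z(Y^+)$.
\end{lemma}

\begin{proof}
Let $C$ be the cobordism from $Y$ to $Y^+$. Attaching the handles of $C\times[0,1]$ converts $W\cup_Y\ol{W'}$ into $(W\cup C)\cup_{Y^+}\ol{(W'\cup C)}$. By Lemma~\ref{lem.handles}(1), further subcritical handles convert $W\cup C$ into a manifold $W^+$ that is $m$-connected over $K$, and likewise for $W'$. Codiagonals raise connectivity by one, so both maps in
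$$ W^+\cup_{Y^+}\ol{W'^+}\longrightarrow K\sqcup_{Y^+}K'\longrightarrow K\sqcup_LK' $$
are $m$-connected. The matrix entry is therefore $Z(W^+\cup_{Y^+}\ol{W'^+})$, times a power of $\lambda$ depending only on the row and a power depending only on the column.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.ungauge}]
Let $\cK$ be the $(\infty,1)$-category of finite complexes over $B$, so that $\Ind(\cK)$ consists of all spaces over $B$. Let $h(K)$ be the monoid of isomorphism classes of closed $n$-dimensional $K$-manifolds. Condition (Z1) is clear. All $m$-connected maps are invisible and codiagonals raise connectivity, so (Z3) holds, and $m$-connected maps have depth zero.

For (Z2), fix $L\to L'$. Applying Lemma~\ref{lem.handles}(1) to the empty manifold gives an $(n-1)$-dimensional $L$-manifold $N$, with handles of index less than $m$, such that $S=\partial N$ is $(m-1)$-connected over $L$. So is $N$, because $S\to N$ is $m$-connected. By handles of index less than $m$, convert $S\times[0,1]$ into a cobordism $P$ that is $(m-1)$-connected over $L'$. The chain $Y_r=\ol N\circ P^r\circ N$ is then $(m-1)$-connected over $L_r$. It bounds $N\times[0,1]$ with $r$ sets of these handles attached. Lemma~\ref{lem.rank}, with $Y=\emptyset$, gives $\dim\cA(L_r)\leq\rk_Z(Y_r)$.

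Theorem~\ref{thm.criterion} now supplies $X\to B$ and a partition function $Z'$ for $X$-manifolds with
\begin{equation}\label{eq.ungauged}
z(K,M)=\int_{f\in\Map_B(K,X)}Z'(f_*M).
\end{equation}
Taking $K=M$ shows that $Z$ is the gauging of $Z'$. By \eqref{eq.zreduced}, the relation $(\id_K,M')=\lambda^{\chi(U,M)}(\id_K,M)$ holds in $\cA(K)$, so $Z'$ is reduced.

The fibres of $X\to B$ are mapping spaces out of points, so they are $\pi$-finite. They have $\pi_j=0$ for $j\geq m$ because $S^j\to D^{j+1}$ has depth zero. They are nonempty because $Z(S^n)\neq0$. To see that they are connected, attach a $1$-cell $e$ to any $K$. If $M$ is $m$-connected over $K$, then a $1$-handle running along $e$ makes it $m$-connected over $K\cup e$. Simplicity gives $z(K\cup e,M)=\lambda Z(S^n)^{-1}z(K,M)$. Thus, for $g:S^0\to D^1$, the element $\int_g1$ is a nonzero scalar. By \eqref{eq.integrate}, any two points of a fibre are joined by a path.

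For uniqueness, suppose that $Z$ is the gauging of some reduced $Z'$ along some admissible map. A trivial $m$-handle does not change the space of lifts to $X$, so the parameter of $Z'$ is our $\lambda$. Then \eqref{eq.ungauged} holds when $M$ is $m$-connected over $K$, and hence always, by \eqref{eq.zreduced}. So the uniqueness in Theorem~\ref{thm.criterion} applies.

Finally, let $Y=\bigsqcup_rS^m\times S^m$, mapped to a base point. The space $X$ has a model with finite skeleta. Let $L$ be its $n$-skeleton, so that every $X$-manifold bounded by $Y$ comes from an $L$-manifold. The pairing on $\cA(L)$ is nondegenerate, so the homomorphism $\cA(L)\to\bC$ attached to $L\to X$ is given by pairing with a fixed element. Thus, for closed $L$-manifolds $M$,
$$ Z'(M)=\sum_ic_i\,z(K_i,M_i\sqcup M) $$
for a fixed finite list of numbers $c_i$ and pairs $(L\to K_i,M_i)$. Choose $Y_i$ that is obtained from $\emptyset$ by handles of index less than $m$ and is $(m-1)$-connected over $K_i$. Lemma~\ref{lem.rank}, with all three complexes equal to $K_i$, gives
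$$ \rk_{Z'}(Y)\leq\sum_i\rk_Z\bigl(Y_i\,\#\,r(S^m\times S^m)\bigr). $$
These connected sums are chains.
\end{proof}

\section{The middle dimension}\label{sec.middle}

In this section we show that a reduced theory is a Gauss sum. Fix an admissible $X\to B$ and a reduced partition function $Z'$ for $X$-manifolds, with parameter $\lambda$. Put $\pi=\pi_1X$, which is finite, and $\Lambda=\bZ[\pi]$. For a $2k$-dimensional $X$-manifold $V$, set
$$ \hZ(V)=\lambda^{-\chi(V)}Z'(\partial V). $$
This is multiplicative, and is unchanged by attaching handles of index less than $k$.

\subsection{Handlebodies and disks}

Our goal is:

\begin{theorem}\label{thm.middle}
Suppose that the ranks $\rk_{Z'}(\bigsqcup_rS^m\times S^m)$ are finite and grow at most exponentially. Then $Z'$ is a Chern--Simons partition function, and its datum is unique up to isomorphism.
\end{theorem}

We will show that $\hZ$ defines a function on $\Lambda$-modules equipped with a bordism class, and then apply Theorem~\ref{thm.criterion} a second time. Besides the Whitney trick, we use two classical results. Both apply because $k\geq3$.
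\begin{itemize}
\item (Wall \cite{W2}.) Let $C$ be a compact connected $d$-manifold and $\partial_-C$ a union of boundary components. If $(C,\partial_-C)$ is $j$-connected and $j\leq d-4$, then $C$ is built on $\partial_-C$ from handles of index greater than $j$.
\item (Hudson \cite{Hu}.) A smooth concordance of embeddings of codimension at least three in $M$ is carried to a product by an ambient isotopy of $M\times[0,1]$ fixed on $M\times\{0\}$.
\end{itemize}

Call an $X$-manifold \emph{full} if it is connected and its fundamental group maps isomorphically to $\pi$. A \emph{handlebody} is a $2k$-dimensional $X$-manifold built from handles of index at most $k$. For a handlebody $V$, put $Q(V)=H_k(V,\partial V;\Lambda)$. The pair $(V,\partial V)$ has cells only in dimensions at least $k$, so
$$ H^k(V,\partial V;Q)=\Hom_\Lambda(Q(V),Q) $$
for every module $Q$. Let $b_V$ be the class corresponding to the identity of $Q(V)$. If $V$ is full, then so is $\partial V$, and $Q(V)=\pi_k(V,\partial V)$ by the Hurewicz theorem.

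A \emph{disk system} in $V$ is a finite disjoint union $D$ of properly embedded $k$-disks. We write $V\sm D$ for the complement of an open tubular neighbourhood.

\begin{lemma}\label{lem.disks}
Let $V$ be a full handlebody.
\begin{enumerate}
\item Every finite list of elements of $Q(V)$ is represented by a disk system. Two disk systems can be made disjoint by an isotopy of one of them.
\item $V\sm D$ is a full handlebody, and $Q(V\sm D)$ is the quotient of $Q(V)$ by the submodule generated by the disks.
\item If $D$ is a single disk whose class is zero, then $\hZ(V\sm D)=\hZ(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is the piping argument of \cite[Chapter 4]{W1}. Disks in general position have isolated double points. Join a double point to the boundary by an arc in each sheet. Since $(V,\partial V)$ is $1$-connected, the two arcs bound a triangle with third side in $\partial V$. In general position the triangle is embedded and otherwise misses the disks. Sliding one sheet across it removes the double point. When the sheets belong to different disk systems, this is an isotopy of one system.

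(2) Removing $D$ does not change the fundamental group of the manifold or of its boundary. By excision, $H_*(V\sm D,\partial(V\sm D);\Lambda)=H_*(V,\partial V\cup D;\Lambda)$. This vanishes below degree $k$ and is the stated quotient in degree $k$. So the pair is $(k-1)$-connected, and Wall's theorem applies.

(3) Move $D$ off the handles of index less than $k$. Its intersection numbers in $\Lambda$ with the cores of the $k$-handles form a cellular chain of $(V,\partial V)$ representing its class. This chain is a boundary. Pushing a finger of $D$ across the core of a $(k-1)$-handle changes the chain by $\pm\gamma$ times the boundary of the dual cell, for any chosen sign and $\gamma\in\pi$. So after an isotopy all the intersection numbers vanish, and the Whitney trick moves $D$ off the cores. Now $D$ lies in a collar of $\partial V$.

Let $V_0\cong V$ be the complement of the collar. Push a finger of $V_0$ along an arc until it meets $D$ in a small boundary-parallel disk $D_0$. The complement of $V_0$ is still a collar, and the rest of $D$ is a concordance in it, of codimension $k$. By Hudson's theorem, $V\sm D\cong V_0\sm D_0$. Removing a boundary-parallel $k$-disk amounts to attaching a $(k-1)$-handle, which does not change $\hZ$.
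\end{proof}

\subsection{From manifolds to modules}

\begin{proposition}\label{prop.modules}
Let $Q$ be a finitely generated $\Lambda$-module and $\alpha\in\Omega(Q)$. There are a full handlebody $V$ and an isomorphism $Q(V)\cong Q$ carrying $[V,b_V]$ to $\alpha$. The number
$$ z(Q,\alpha)=\hZ(V) $$
is the same for all handlebodies with such an isomorphism, full or not.
\end{proposition}

\begin{proof}
We define a number $z(V,b)$, for $b\in H^k(V,\partial V;Q)$, in increasing generality. At each stage we check that it is unchanged by extension by zero.

\emph{Step 1: surjective classes.} Let $V$ be a full handlebody and $b:Q(V)\to Q$ a surjection. Choose a disk system $D$ generating $\ker b$, and set $z(V,b)=\hZ(V\sm D)$. Another choice $D'$ can be made disjoint from $D$. By Lemma~\ref{lem.disks}(2) and (3),
$$ \hZ(V\sm D)=\hZ(V\sm(D\cup D'))=\hZ(V\sm D'), $$
so $z(V,b)$ is well defined.

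Suppose that $V$ lies in the interior of a full handlebody $V'$, and that the extension by zero $b':Q(V')\to Q(V)\to Q$ is surjective. We claim that $z(V',b')=z(V,b)$. Replacing $V$ by $V\sm D$, we may assume that $b$ is an isomorphism, so that $Q(V')\to Q(V)$ is onto. Let $C$ be the closure of the complement of $V$ in $V'$. It is full, because $V$ has a spine of codimension at least three. We have $H_*(V',C;\Lambda)=H_*(V,\partial V;\Lambda)$. So the exact sequence of the triple $(V',C,\partial V')$ shows that $H_j(C,\partial V';\Lambda)$ vanishes for $j<k$ and maps onto $\ker b'$ for $j=k$. By Wall's theorem, $C$ is built on $\partial V$ from handles of index at most $k$. The cocores $D'$ of its $k$-handles generate $\ker b'$, and $V'\sm D'$ is obtained from $V$ by handles of index less than $k$. Hence $z(V',b')=\hZ(V)=z(V,b)$.

\emph{Step 2: arbitrary classes.} Let $V$ be a full handlebody and let $b$ be arbitrary. Form the boundary connected sum of $V$ with copies of $S^k\times D^k$, whose classes are a list of generators of $Q$, and apply Step 1. A further summand does not change the answer: it embeds in a ball, where its class extends to zero, so the claim in Step 1 applies. Hence $z(V,b)$ does not depend on the list, and it agrees with Step 1 for surjective $b$. Given full handlebodies $V\subset V'$, we can add the same summands to both. So $z$ is invariant under all extensions by zero between full handlebodies.

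\emph{Step 3: full manifolds.} Poincar\'e duality identifies $H^k(V,\partial V;Q)$ with $H_k(V;Q^w)$, where $w$ denotes twisting by the orientation character. Extension by zero becomes pushforward. So if $V$ is full, then $b$ extends a class $c$ on some full handlebody $N$ in its interior, for example the union of its handles of index at most $k$. Set $z(V,b)=z(N,c)$.

Let $(N_1,c_1)$ and $(N_2,c_2)$ be two choices. Build $V$ on $N_1$ from handles, and let $N$ be the union of $N_1$ with those of index at most $k$. The remaining cocores have dimension less than $k$, so general position moves $N_2$ into $N$. In $H_k(N;Q^w)$, the difference $c_1-c_2$ is a sum of terms $q[\partial e]$, where $q\in Q$ and $e$ is a $(k+1)$-handle. We must show that adding such a term does not change $z(N,-)$.

Cut the core of $e$ in half. This divides $e$ into a $k$-handle $e_0$ and two $(k+1)$-handles $e_1$ and $e_2$, each of which cancels $e_0$. So $N'=N\cup e_0$, $N'\cup e_1$ and $N'\cup e_2$ are all full handlebodies. Adding $q[\partial e_i]$ does not change $z(N',-)$, since that class dies in $N'\cup e_i$. But $[\partial e]=[\partial e_1]+[\partial e_2]$ in $N'$. Thus $z(V,b)$ is well defined. By construction it is invariant under extension by zero between full manifolds.

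\emph{Step 4: bordisms.} Let $(V,b)$ and $(V',b')$ be full and bordant, through $U$ with $\partial U=V\cup C\cup\ol{V'}$. By Step 3 we may take $V$ and $V'$ to be handlebodies. Make $C$, and then $U$, full by surgeries whose handles have index at most two. The cohomology class extends over these because $k\geq3$. Then $V\cup C$ is full, and replacing $V$ by it we may assume that $U$ is a bordism relative to the boundary.

Both ends of $U$ induce isomorphisms on $\pi_1$, and $\dim U\geq7$. So, as in the proof of the $s$-cobordism theorem, $U$ has a handle decomposition with indices between $2$ and $2k-1$, in increasing order. Every intermediate level is then full. Consecutive levels share the complement $V^\circ$ of a surgery sphere. This too is full, because either that sphere or its dual has codimension at least three. The trace of the surgery is the union of $V^\circ\times[0,1]$ and a ball, and the cohomology class vanishes on the ball. By excision, the classes on the two levels extend a single class on $V^\circ$. By Step 3, $z(V,b)=z(V',b')$.

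\emph{Step 5: conclusion.} Every $\alpha$ has a full representative, again by surgeries with handles of index at most two. The constructions of Steps 3, 2 and 1 turn it into a full handlebody whose class is an isomorphism, without changing the bordism class. For such a handlebody $z=\hZ$, and Step 4 shows that the value depends only on $\alpha$. Finally, any handlebody $V$ becomes full after attaching handles of index at most two. This changes neither $\hZ(V)$, nor $Q(V)\cong H^k(V;\Lambda^w)$, nor $[V,b_V]$.
\end{proof}

\subsection{The Gauss sum}

\begin{proof}[Proof of Theorem~\ref{thm.middle}]
Let $\cK$ be the ordinary category of finitely generated $\Lambda$-modules, let $h=\Omega$, and let $z$ be as in Proposition~\ref{prop.modules}. Condition (Z1) holds because handlebodies are closed under disjoint union. Condition (Z3) holds because in an ordinary category $\nabla^2g$ is an isomorphism. For (Z2) it is enough to show that, if $Q_0$ has $r$ generators, then
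\begin{equation}\label{eq.modulerank}
\textstyle\dim\cA(Q_0)\leq\rk_{Z'}\bigl(\bigsqcup_rS^m\times S^m\bigr).
\end{equation}

Given $(Q_0\to Q,\alpha)$, represent $(Q,\alpha)$ by a full handlebody $V$, and represent the images of the $r$ generators by a disk system $D$. Identify a neighbourhood of $D$, as an $X$-manifold, with a standard $N=\bigsqcup_rD^k\times D^k$. The boundary of $V\sm D$ is the union of $H=\bigsqcup_rD^k\times S^m$ and a manifold $W$, glued along $\bigsqcup_rS^m\times S^m$. Do the same for a second pair $(Q_0\to Q',\alpha')$, and form
$$ T=(V\sm D)\cup_H\ol{(V'\sm D')}. $$
Gluing along a component of $H$ amounts to attaching a $1$-handle and a $k$-handle, so $T$ is a handlebody. The pair $(V,\partial V)$ is obtained from $(V\sm D,W)$ by adding relative cells of dimension $2k$, so the two have the same homology through degree $k$. Also $H_j(H,\partial H;\Lambda)$ is $\Lambda^r$ for $j=k$ and zero for $j<k$. By Mayer--Vietoris, $Q(T)=Q\sqcup_{Q_0}Q'$.

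Attaching $N\times[0,1]$ to $(V\sqcup\ol{V'})\times[0,1]$ gives a bordism from $V\sqcup\ol{V'}$ to $T$. Its lowest homology relative to the side boundary is the same pushout, in degree $k$. So the cohomology classes extend over it, and $[T,b_T]=\alpha-\alpha'$. Therefore
$$ z(Q\sqcup_{Q_0}Q',\alpha-\alpha')=\hZ(T)=\lambda^{\chi(H)-\chi(V\sm D)-\chi(V'\sm D')}\,Z'(W\cup\ol{W'}), $$
which proves \eqref{eq.modulerank}.

Theorem~\ref{thm.criterion} gives a module $A$, which is finite because $\Hom_\Lambda(\Lambda,A)$ is, and a character $\omega$ of $\Omega(A)$. Equation \eqref{eq.represent} says exactly that $\hZ(V)=G(V)$ for all handlebodies $V$. In particular this property determines $(A,\omega)$.

Now let $V$ be arbitrary. Let $V_k$ be the union of its handles of index at most $k$, and put $e=\chi(V,V_k)$. Turned upside down, the other handles form a subcritical cobordism from $\partial V$ to $\partial V_k$. Hence
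$$ \hZ(V)=\lambda^{-2e}\,\hZ(V_k). $$
On the other hand, $G(V_k)$ is a sum over the cellular $k$-cycles of $V$ with coefficients in $A^w$, and $G(V)$ is the corresponding sum over homology classes, multiplied by $\prod_{j>k}|H_j(V;A^w)|^{(-1)^{j-k}}$. Counting the chains in degrees above $k$ gives
$$ G(V)=|A|^{(-1)^ke}\,G(V_k). $$
Apply both formulas to a ball, decomposed with a cancelling pair of handles of indices $k$ and $k+1$. Here $\hZ(V)=G(V)=1$ and $e=\pm1$, so $\lambda^2=|A|^{(-1)^m}$. The two formulas now show that $\hZ(V)=G(V)$ for every $V$. This is \eqref{eq.CS}, and for closed $V$ it is anomaly cancellation.
\end{proof}

\section{Existence and unitarity}\label{sec.converse}

This final section shows that every theory on the list exists and is simple and tame, and it determines which are reflection positive. Fix an admissible $X\to B$ and a Chern--Simons datum $(A,\omega,\lambda)$ on $X$. The group $\Omega(A)$ is finite, so $\omega$ takes values in roots of unity. The group $\Omega_n(X)$ is also finite: it is finitely generated, and rationally it is a summand of the $n$th homology of the universal cover of $B$.

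\subsection{Constructing Chern--Simons theories}

\begin{lemma}\label{lem.quadratic}
There is a nondegenerate bicharacter $\beta$ on $A$ such that
$$ \omega(V,b+b')=\omega(V,b)\,\omega(V,b')\,\beta\bigl(\langle b\cup b',[V]\rangle\bigr). $$
\end{lemma}

\begin{proof}
The kernel of $\Omega(A\oplus A)\to\Omega(A)\oplus\Omega(A)$ is the reduced bordism group of the fibrewise smash product $K(A,k)\wedge K(A,k)$. The fibres have their first homotopy in degree $2k$. So this kernel is $H_0(X;(A\otimes A)^w)$, and is detected by the cup product. This gives $\beta$. On $V=S^k\times S^k$, a class dual to one of the factors is supported in a copy of $S^k\times D^k$ that embeds in a ball, so $\omega$ is $1$ on it. Hence $G(V)=|A|^{(-1)^k}\sum_{a,a'}\beta(a,a')$, and $\lambda^{\chi(V)}G(V)$ is the order of the radical of $\beta$. By assumption this is $1$.
\end{proof}

\begin{lemma}\label{lem.gram}
Let the $2k$-dimensional $X$-manifolds $V_i$ all contain a fixed $n$-dimensional $X$-manifold $H$ in their boundaries. There are positive weights $\mu$ and functions $v_i$ on $H^k(H,\partial H;A)$ such that
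$$ G(V_i\cup_H\ol{V_j})=\sum_c\mu(c)\,v_i(c)\,\ol{v_j(c)},\qquad v_i(0)=G(V_i). $$
All the $v_i$ are supported on one set of at most $|H^m(\partial H;A)|$ elements.
\end{lemma}

\begin{proof}
Represent each class $c$ by a section over $H$. An \emph{extension} of $c$ will mean a section over some $V_i$ that restricts to $c$ and vanishes on the rest of the boundary. If $c$ has extensions, fix one, $(V_c,b_c)$, taking $b_c=0$ when $c=0$. Let $v_i(c)$ be the integral of $\omega\bigl((V_i,b)\cup_H\ol{(V_c,b_c)}\bigr)$ over the extensions $b$ of $c$ to $V_i$. With these sections understood, we have
$$ [V_i\cup_H\ol{V_j}]=[V_i\cup_H\ol{V_c}]-[V_j\cup_H\ol{V_c}] $$
in $\Omega(A)$. The formulas follow from Fubini's theorem.

A class $x\in H^m(H,\partial H;A)$ suspends to a degree $k$ class supported in a collar of $H$. Adding it permutes the extensions of $c$. By Lemma~\ref{lem.quadratic}, it multiplies the integrand by $\omega(H\times[0,1],x)\,\beta(\langle c\cup x,[H]\rangle)^{\pm1}$. So $v_i(c)=0$ unless this factor is $1$ for all $x$. By Poincar\'e duality, that condition determines the image of $c$ in $H^k(H;A)$. It therefore confines $c$ to one coset of the image of $H^m(\partial H;A)$.
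\end{proof}

\begin{proposition}\label{prop.exist}
There is a Chern--Simons partition function $Z'$ with the given datum, and it is unique up to multiplication by a character of $\Omega_n(X)$. Any such $Z'$ has the following properties.
\begin{enumerate}
\item $Z'(\ol M)=\ol{Z'(M)}$, and $Z'(M)$ is a root of unity times the square root of a nonnegative rational number.
\item $Z'$ is reduced, with parameter $\lambda$.
\item $\rk_{Z'}(Y)\leq|\Omega_n(X)|\cdot|H^m(Y;A)|$.
\item If $\lambda>0$, then $Z'$ is reflection positive.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\partial V_1=\partial V_2=M$, and apply Lemma~\ref{lem.gram} with $H=M$. By anomaly cancellation, all four inner products of the two vectors $\lambda^{\chi(V_i)}v_i$ equal $1$. So the vectors are equal. Evaluating at $c=0$ shows that \eqref{eq.CS} defines $Z'$ on null-bordant manifolds. There it is multiplicative and satisfies $Z'(\ol M)=\ol{Z'(M)}$.

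For any closed $M$, put $\nu(M)=Z'(M\sqcup\ol M)=G(M\times[0,1])$. Cup products of relative classes on a cylinder vanish, so this Gauss sum is a positive rational multiple of the sum of a character. Thus $\nu$ is multiplicative with nonnegative rational values. Let $\mathcal S$ be the monoid on which $\nu\neq0$, and let $\mathcal S_0$ consist of its null-bordant elements. The group completion of $\mathcal S_0$ injects into that of $\mathcal S$, because $M\sqcup\ol M\in\mathcal S_0$ for all $M\in\mathcal S$. The quotient is the image $\Omega'\subset\Omega_n(X)$ of $\mathcal S$. Since $\bC^\times$ is divisible, $Z':\mathcal S_0\to\bC^\times$ extends to $\mathcal S$, uniquely up to a character of $\Omega'$, and such characters extend to $\Omega_n(X)$. Setting $Z'=0$ outside $\mathcal S$ gives a partition function with the given datum.

Now let $Z'$ be any partition function with this datum. Some disjoint union of copies of $M$ bounds, so $|Z'(M)|=|Z'(\ol M)|$. Together with $Z'(M)Z'(\ol M)=\nu(M)\geq0$, this gives $Z'(\ol M)=\ol{Z'(M)}$ and $|Z'(M)|^2=\nu(M)$. In particular $Z'$ vanishes exactly outside $\mathcal S$, which completes the proof of uniqueness. A power of $Z'(M)$ is a real multiple of the sum of a quadratic function on a finite abelian group. The phase of such a sum, when it is nonzero, is a root of unity. This proves (1).

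For (2), let $U$ be a subcritical cobordism from $M$ to $M'$. If $[M]\notin\Omega'$, both values vanish. Otherwise choose $M''\in\mathcal S$ and $V$ with $\partial V=M\sqcup M''$. Attaching $U$ does not change the homology of $V$ in degrees at least $k$. So $G(V\cup U)=G(V)$, and (2) follows from \eqref{eq.CS}.

For (3) and (4), sort the manifolds $W_i$ bounded by $Y$ into classes, putting $W_i$ with $W_j$ if $[W_i\cup\ol{W_j}]\in\Omega'$. The matrix $Z'(W_i\cup\ol{W_j})$ is block diagonal, with at most $|\Omega_n(X)|$ blocks. Fix a member $H$ of one class. For each $W_i$ in that class, choose $M_i\in\mathcal S$ and $V_i$ with $\partial V_i=M_i\sqcup(W_i\cup\ol H)$. Then
$$ Z'(M_i)\,Z'(W_i\cup\ol{W_j})\,\ol{Z'(M_j)}=\lambda^{\chi(V_i)+\chi(V_j)-\chi(H)}\,G(V_i\cup_H\ol{V_j}), $$
and both claims follow from Lemma~\ref{lem.gram}.
\end{proof}

\subsection{Completing the classification}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
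If $Z$ is simple and tame, Theorems~\ref{thm.ungauge} and~\ref{thm.middle} give the required presentation. They also give its uniqueness, since Chern--Simons partition functions are reduced.

Conversely, let $Z$ be the gauging of a Chern--Simons partition function $Z'$ along an admissible map with fibre $F$. Lifts of $S^n$ extend uniquely over the disk, so
\begin{equation}\label{eq.sphere}
Z(S^n)=\lambda\,|F|.
\end{equation}
Let $U$ be the trace of a surgery on a $0$-sphere, from $M$ to $M'$. Lifts of $M'$ extend uniquely over $U$, and each lift of $M$ has a space of extensions equivalent to $\Omega F$. Since $Z'$ is reduced, $Z(M')=\lambda^{-1}|\Omega F|\,Z(M)=Z(M)/Z(S^n)$. So $Z$ is simple.

By Fubini's theorem,
\begin{equation}\label{eq.glue}
Z(W\cup_Y\ol{W'})=\int_{f\in\Map_B(Y,X)}\int_x\int_{x'}Z'\bigl((W,x)\cup_{(Y,f)}\ol{(W',x')}\bigr),
\end{equation}
where $x$ and $x'$ range over the extensions of $f$. So $\rk_Z(Y)$ is at most the sum of the $\rk_{Z'}(Y,f)$ over the homotopy classes of lifts $f$. The number of these classes and the orders $|H^m(Y;A)|$ are at most exponential in the number of cells of $Y$. For a chain $Y_r$, that number is linear in $r$. By Proposition~\ref{prop.exist}(3), $Z$ is tame.
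\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.main}]
There are countably many admissible maps, and countably many finite modules for each. These leave finitely many choices for $\omega$, $\lambda$ and $Z'$. Gauging is a finite sum with rational weights, so the statements about values follow from Proposition~\ref{prop.exist}(1) and \eqref{eq.sphere}. The sphere is a double, so reflection positivity implies $Z(S^n)>0$. Conversely, if $Z(S^n)>0$ then $\lambda>0$, and $Z$ is reflection positive by Proposition~\ref{prop.exist}(4) and \eqref{eq.glue}.
\end{proof}

\subsection{Physical interpretation: condensation}

We close with an informal reading of the result. The algebras $\cA(L)$ of Section~\ref{sec.ungauge} consist of operators that can be supported on complexes of dimension less than $m$. Such operators cannot link one another, and Theorem~\ref{thm.ungauge} says that they are always the Wilson operators of a finite higher gauge field. After ungauging, only the $m$-dimensional operators remain. Theorem~\ref{thm.middle} says that they form a finite abelian group $A$, with linking phase $\beta$. So there is no analogue, in these dimensions, of nonabelian anyons that do not come from gauging. The reason is that intersections of disks can be removed when $k\geq3$.

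Gauging a finite symmetry is the basic example of a condensation in \cite{GJF}. In that language, Theorem~\ref{thm.main} says that every topological order of odd dimension at least five is a condensate of an abelian Chern--Simons theory. When $A=0$ that theory is invertible. Thus, at the level of partition functions, the global theories with one state on the sphere are all reached by condensation, provided that one may start from a Gauss sum instead of the vacuum.

\end{document}
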